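\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\Knum}{K_{\mathrm{num}}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
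\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ob}{ob}

\title{Components of the Stability Manifold of a Calabi-Yau Threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any smooth projective Calabi-Yau threefold over $\C$. We prove that the space of Bridgeland stability conditions on $X$ has infinitely many connected components. This extends to all Calabi-Yau threefolds the results of Nordskova and Ouchi-Yoshida on general complete intersections. The proof combines isolated points of Noether-Lefschetz loci with ramified liftings of line bundles from characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
We show that the stability manifold of a Calabi-Yau threefold is always disconnected. The reason is arithmetic: the threefold can be defined over a finitely generated field, but its rigid sheaves cannot all be defined over one such field.

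\begin{defn}
A Calabi-Yau threefold is a smooth connected projective threefold $X$ over $\C$ with $\omega_X\simeq\cO_X$ and $H^1(X,\cO_X)=0$.
\end{defn}

\noindent
Fix a torsion-free quotient $\Lambda$ of the numerical Grothendieck group $\Knum(X)$. We write $\Stab(X)$ for the space of stability conditions on $D^b(X)$ with the support property with respect to $\Lambda$. By \cite{bridgeland,bayer}, it is a complex manifold, and the central charge gives a local homeomorphism
$$\Stab(X)\to\Hom(\Lambda,\C).$$
Mirror symmetry relates this space to the complex moduli of the mirror. Constructions of stability conditions reach one component at a time, which leaves a basic question.

\begin{question}\label{question}
For which Calabi-Yau threefolds is $\Stab(X)$ connected?
\end{question}

\begin{remark}
In dimension 1, the stability manifold is always connected \cite{bridgeland,okada,macri}. For K3 surfaces, Bridgeland \cite{bridgelandk3} conjectured that every autoequivalence preserves the distinguished component, and this was proved in Picard rank one by Bayer-Bridgeland \cite{bb}.
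\end{remark}

\noindent
In dimension 3, even the existence of stability conditions was open for a long time. Bayer-Macr\`i-Stellari \cite{bms} constructed them on Calabi-Yau quotients of abelian threefolds, and C.~Li \cite{liquintic} on the quintic. Li \cite{li} has now shown that $\Stab(X)\neq\emptyset$ for every smooth projective $X$, with $\Lambda$ induced by a projective embedding. For threefolds with trivial canonical bundle, the preprint \cite{openai} treats $\Lambda=\Knum(X)$.

The first smooth projective varieties with disconnected stability manifold were found by Nordskova \cite{nordskova}, who proved that a very general quintic has infinitely many components. Ouchi-Yoshida \cite{oy} obtained infinitely many components sharing one central charge for a list of varieties which includes the general complete intersection Calabi-Yau threefolds in projective space. We answer Question \ref{question} for all $X$ and all $\Lambda$.

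\begin{theorem}\label{main}
Let $X$ be a Calabi-Yau threefold, and let $\sigma\in\Stab(X)$. The stability conditions with the same central charge as $\sigma$ meet infinitely many connected components of $\Stab(X)$.
\end{theorem}

\begin{remark}
There is no genericity hypothesis. The theorem applies to every smooth quintic, to rigid Calabi-Yau threefolds, and to Calabi-Yau \'etale quotients of abelian threefolds, which contain no rational curves. The proof also applies without change to the space of all locally finite numerical stability conditions, the one considered in \cite{bridgeland,nordskova}. That space is nonempty by \cite{li}, so it has infinitely many components for every $X$.
\end{remark}

\noindent
To separate components, we choose a model of $X$ over a finitely generated field $K\subset\C$. For $K$ large enough, $\Aut(\C/K)$ acts on $\Stab(X)$ preserving central charges, and stabilizers are constant along each component. Twisting by a spherical sheaf whose support has many Galois conjugates changes the stabilizer. Most of the paper is devoted to constructing such sheaves.

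\begin{theorem}\label{sheaves}
Let $X$ be a Calabi-Yau threefold with a model over a finitely generated field $K\subset\C$. After replacing $K$ by a finitely generated extension, the following holds for infinitely many primes $p$. There are spherical sheaves $E_0$ and $E_1$ on $X$ such that:
\begin{itemize}
\item $E_0$ is defined over $K$, and $E_1$ over a finite extension of $K$.
\item $E_0$ and $E_1$ have the same Chern character in $H^*(X,\Q)$.
\item The support of $E_1$ is an irreducible surface with at least $p-1$ distinct Galois conjugates over $K$.
\end{itemize}
\end{theorem}

\noindent
A very ample surface $S\subset X$ moves in a linear system of dimension $p_g(S)$, which is also the expected codimension of a Noether-Lefschetz locus. By a theorem of Voisin, some of these loci are reduced isolated points, and each such point gives a spherical sheaf. These points are dense in the linear system, but that does not force them to be irrational, since $K$ may itself be dense in $\C$. We therefore reduce one such pair $(S,M)$ modulo $p$, and lift $M^{\otimes p}$ to a different surface over a ramified extension of $\Z_p$. This is an analogue of Gross's quasi-canonical liftings \cite{gross}, with the formal Brauer group in place of the formal group of an elliptic curve.

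\section{Rigid Line Bundles}
\noindent
Let $L$ be a very ample line bundle on $X$, and let $i:S\hookrightarrow X$ be a smooth member of $|L|$. Kodaira vanishing and $H^1(\cO_X)=0$ show that $S$ is connected with $H^1(S,\cO_S)=0$. The tangent space to $|L|$ at $S$ is $H^0(S,L|_S)$, and $L|_S\simeq\omega_S$ by adjunction. Hence
$$N:=\dim|L|=h^2(S,\cO_S)>0.$$
For $M\in\Pic(S)$, the obstruction to extending $M$ over a first-order deformation of $S$ in $X$ is a linear map
$$\mu_M:H^0(S,L|_S)\to H^2(S,\cO_S).$$
Up to a nonzero constant, it is the contraction of the Kodaira-Spencer class with $c_1(M)$. We write $\mu_\lambda$ for the contraction with an arbitrary class $\lambda\in H^1(S,\Omega_S)$. The definition of $\mu_M$ as an obstruction makes sense over any base ring, and it commutes with base change.

\begin{defn}
The pair $(S,M)$ is rigid if $\mu_M$ is bijective.
\end{defn}

\noindent
Since $\mu_{M^{\otimes n}}=n\mu_M$, rigidity passes to nonzero powers of $M$ in characteristic 0.

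\begin{lemma}\label{spherical}
If $(S,M)$ is rigid, then $E=i_*M$ is spherical, that is, $\Ext^*_X(E,E)\simeq\C\oplus\C[-3]$.
\end{lemma}
\begin{proof}
We have $\Hom(E,E)=\C$, so by Serre duality it is enough to show that every flat deformation $\mathcal E$ of $E$ over $\C[\eps]$ is trivial. By Nakayama's lemma, $\mathcal E$ is locally generated by one element. It is therefore a line bundle on the subscheme defined by its annihilator, and this subscheme is a flat deformation of $S$ in $X$. Its tangent vector lies in $\ker\mu_M=0$. Thus $\mathcal E$ is a deformation of $M$ on $S\times\Spec\C[\eps]$, which is trivial because $H^1(S,\cO_S)=0$.
\end{proof}

\noindent
Rigid pairs exist by the following result of Voisin \cite{voisin92}, in the form given in \cite[Section 2]{voisin06} (Proposition 2 of the arXiv version). The hypothesis $H^2(X,\cO_X)=0$ made there holds by Serre duality.

\begin{theorem}[Voisin]\label{voisin}
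Let $X$ be a Calabi-Yau threefold, and let $H$ be very ample. For $n\gg0$ and general $S\in|nH|$, there is a class $\lambda\in H^1(S,\Omega_S)$ such that $\mu_\lambda$ is surjective.
\end{theorem}

\begin{cor}\label{exists}
For some very ample $L$, there is a rigid pair $(S,M)$ with $S\in|L|$.
\end{cor}
\begin{proof}
This is Green's density argument \cite[5.3.4]{voisinbook}. Take $S$ and $\lambda$ as in Theorem \ref{voisin}. Then $\mu_\lambda$ is bijective. This condition is Zariski open in $\lambda$, so we may take $\lambda$ real. Trivialize the cohomology of the surfaces $S_b$ over a small ball in $|L|$ around $S$. A class $\alpha\in H^2(S,\R)$ gives a holomorphic section $b\mapsto\alpha_b^{0,2}$ of the rank $N$ bundle with fibers $H^2(S_b,\cO_{S_b})$. By Griffiths' formula, its derivative at a zero is $\mu_\alpha$, up to sign. The implicit function theorem shows that for $\alpha$ close to $\lambda$, the section has a zero at which $\mu_\alpha$ is bijective. Choose $\alpha$ rational. A positive multiple of it is the class of a line bundle, by the Lefschetz theorem on $(1,1)$-classes.
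\end{proof}

\noindent
Choose a basis $f_0,\dots,f_N$ of $H^0(X,L)$. For $b=(b_1,\dots,b_N)$, we now write
$$S_b=\Big\{f_0+\sum_{j=1}^N b_jf_j=0\Big\}.$$
Distinct vectors $b$ give distinct surfaces. In these coordinates, $\mu_M(w)$ is the obstruction to extending $M$ from $S_b$ to $S_{b+\eps w}$.

\begin{lemma}\label{algebraic}
Suppose that $X$, $L$ and the $f_j$ are defined over $K\subset\C$, and let $\Omega$ be any field containing $K$. If $(S_b,M)$ is a rigid pair over $\Omega$, then the $b_j$ are algebraic over $K$.
\end{lemma}
\begin{proof}
Otherwise there is a $K$-derivation $D$ of $\Omega$ with $Db\neq0$. Base change along the $K$-algebra homomorphism
$$\Omega\to\Omega[\eps],\qquad a\mapsto a+\eps Da,$$
gives an extension of $M$ to $S_{b+\eps Db}$. Thus $\mu_M(Db)=0$, contrary to rigidity.
\end{proof}

\section{Deformation Theory}\label{deformation}
\noindent
In this section we find equations, in mixed characteristic, for the locus where the $p$-th power of a line bundle survives. The tool is the formal Brauer group of Artin-Mazur \cite{am}, which Artin \cite{artin} used to study deformations of line bundles on K3 surfaces. We need explicit coordinates on it, so we include the construction.

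Let $\cX$ be a smooth projective threefold over $\Z_p$, and let $f_0,\dots,f_N$ be sections of a line bundle on it. Assume that $S_0=\{f_0=0\}$ is smooth of relative dimension 2 over $\Z_p$, and that its special fiber $\ov S$ satisfies
$$h^1(\ov S,\cO)=0,\qquad h^2(\ov S,\cO)=N.$$
Let $M_0\in\Pic(S_0)$. Set $B=\Z_p[[t_1,\dots,t_N]]$, and let $\cS\subset\cX_B$ be defined by $f_0+\sum t_jf_j$. This scheme is projective over $B$ and smooth along the closed fiber, hence smooth over $B$.

The complex $R\Gamma(\cS,\cO)$ is represented by a minimal complex of free $B$-modules, of ranks $h^q(\ov S,\cO)$. Its term in degree 1 vanishes. Therefore $H^2(\cS,\cO)$ is free of rank $N$, and for every $B$-module $Q$,
\begin{equation}\label{basechange}
\begin{gathered}
H^1(\cS,\cO\otimes_BQ)=H^3(\cS,\cO\otimes_BQ)=0,\\
H^2(\cS,\cO\otimes_BQ)=H^2(\cS,\cO)\otimes_BQ.
\end{gathered}
\end{equation}
Choose three hypersurface sections with no common point on $\ov S$, and lift their equations to $B$. The complements $U_0,U_1,U_2$ form an affine cover of $\cS$, for which every ordered \v Cech 2-cochain is a cocycle. Fix functions
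$$c_1,\dots,c_N\in\Gamma(U_0\cap U_1\cap U_2,\cO)$$
representing a basis of $H^2(\cS,\cO)$. This basis determines two $N\times N$ matrices:
\begin{itemize}
\item $J$, with entries in $\Z_p$, is the matrix of $\mu_{M_0}:\Z_p^N\to H^2(S_0,\cO)$.
\item $F$, with entries in $\FF_p$, is the matrix of Frobenius $c\mapsto c^p$ on $H^2(\ov S,\cO)$.
\end{itemize}
For a nilpotent commutative $B$-algebra $I$ (without unit), the sheaf $1+\cO\otimes_BI$ is a group under multiplication. Using Zariski cohomology, set
$$G(I)=H^2(\cS,1+\cO\otimes_BI).$$

\begin{lemma}\label{coordinates}
The map $\psi:I^{\oplus N}\to G(I)$ sending $x$ to the class of $1+\sum x_jc_j$ is a bijection, natural in $I$.
\end{lemma}
\begin{proof}
Naturality is clear. Let $I'$ be the last nonzero power of $I$, so that $II'=0$. Since $\cS$ is flat over $B$, we have an exact sequence
$$0\to\cO\otimes I'\to1+\cO\otimes I\to1+\cO\otimes(I/I')\to1.$$
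The third sheaf is filtered by sheaves of the form $\cO\otimes Q$, so it has no $H^1$. By \eqref{basechange}, we obtain an exact sequence
$$0\to(I')^{\oplus N}\overset{\psi}\to G(I)\to G(I/I')\to0.$$
For $x\in I^{\oplus N}$ and $y\in(I')^{\oplus N}$, we have $\psi(x+y)=\psi(x)\psi(y)$. Bijectivity for $I/I'$ thus implies bijectivity for $I$, and we conclude by induction on the order of nilpotence.
\end{proof}

\noindent
Applying the lemma to the ideals $(x)/(x)^m$ of $B[x_1,\dots,x_N]/(x)^m$, we get a vector of power series $P(t,x)\in B[[x]]^{\oplus N}$, without constant term in $x$, such that
$$\psi(x)^p=\psi(P(t,x)).$$
By naturality, this identity holds for every $I$. Write $x^{(p)}=(x_1^p,\dots,x_N^p)$.

\begin{lemma}\label{pseries}
The series $P$ satisfies
\begin{align*}
P&\equiv px &&\text{modulo }(x)^2,\\
P&\equiv 0 &&\text{modulo }(p)+(x)^p,\\
P&\equiv Fx^{(p)} &&\text{modulo }(p,t)+(x)^{p+1}.
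\end{align*}
\end{lemma}
\begin{proof}
The first congruence holds because $\psi$ is additive when $I^2=0$. When $pI=0$, we have
$$\Big(1+\sum x_jc_j\Big)^p=1+\sum x_j^pc_j^p.$$
This equals 1 modulo $(x)^p$, which gives the second congruence. For the third, take $I=(x)/(x)^{p+1}$ over $B/(p,t)=\FF_p$. The right side then lies in the additive subsheaf $\cO\otimes I^p$, where its class has coordinates $Fx^{(p)}$.
\end{proof}

\noindent
Now let $C$ be a $B$-algebra, and let $I\subset C$ be a nilpotent ideal containing the images of the $t_j$. Then $\cS_{C/I}=S_0\times_{\Z_p}C/I$, and we also write $M_0$ for the pullback of $M_0$ to this scheme. The sequence
$$1\to1+I\cO_{\cS_C}\to\cO_{\cS_C}^\times\to\cO_{\cS_{C/I}}^\times\to1$$
gives an exact sequence, natural in $(C,I)$:
\begin{equation}\label{obstruction}
0\to\Pic(\cS_C)\to\Pic(\cS_{C/I})\overset{\ob}\longrightarrow G(I).
\end{equation}
Indeed, $\cS_C\to\cS$ is affine and $1+I\cO_{\cS_C}$ is filtered by quasi-coherent sheaves. Its cohomology is therefore that of its direct image $1+\cO\otimes_BI$, which has no $H^1$.

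Taking $C=B/(t)^m$ and $I=(t)/(t)^m$ for all $m$, we obtain $s(t)\in B^{\oplus N}$ with $\ob(M_0)=\psi(s(t))$. By the definition of $\mu_{M_0}$,
\begin{equation}\label{linear}
s(t)\equiv Jt\quad\text{modulo }(t)^2.
\end{equation}
Set $\gamma(t)=P(t,s(t))\in B^{\oplus N}$.

\begin{prop}\label{equations}
For $(C,I)$ as above, the line bundle $M_0^{\otimes p}$ on $\cS_{C/I}$ extends to $\cS_C$ if and only if $\gamma(t)$ maps to zero in $C^{\oplus N}$. The extension is unique up to isomorphism.
\end{prop}
\begin{proof}
The map $B\to C$ factors through some $B/(t)^m$. By naturality,
$$\ob(M_0^{\otimes p})=\psi(s(t))^p=\psi(\gamma(t))\in G(I).$$
Both claims follow from \eqref{obstruction} and Lemma \ref{coordinates}.
\end{proof}

\section{Ramified Liftings}
\noindent
We keep the notation of Section \ref{deformation}. The equation $\gamma(t)=0$ has the solution $t=0$, corresponding to $(S_0,M_0^{\otimes p})$. To find another one, let
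$$R=W(\ov\FF_p)[\pi],\qquad\pi^{p-1}=-p.$$
This is a complete discrete valuation ring with uniformizer $\pi$. Let $\Omega$ be its fraction field.

\begin{prop}\label{lifting}
Suppose that $J\in GL_N(\Z_p)$ and that $F$ is not nilpotent. Then there are a vector $b\in\pi R^{\oplus N}$, not divisible by $\pi^2$, and a line bundle $M_1$ on the smooth $R$-scheme $S_b$ such that:
\begin{itemize}
\item $M_1$ and $M_0^{\otimes p}$ have isomorphic restrictions to $\ov S\times\ov\FF_p$.
\item The generic fiber of $(S_b,M_1)$ is a rigid pair over $\Omega$.
\end{itemize}
\end{prop}
\begin{proof}
Substitute $t=\pi u$, so that $s(\pi u)\equiv\pi Ju$ modulo $\pi^2$ by \eqref{linear}. We compute $\gamma(\pi u)$ modulo $\pi^{p+1}$, sorting the terms of $P$ by their degree in $x$ and using Lemma \ref{pseries}. The linear term contributes $p\pi Ju=-\pi^pJu$. The terms of degrees $2,\dots,p-1$ are divisible by $p\pi^2$, and those of degree greater than $p$ by $\pi^{p+1}$, so neither group contributes. The terms of degree $p$ contribute $\pi^pF(Ju)^{(p)}$. Hence
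$$h(u):=\pi^{-p}\gamma(\pi u)$$
is a vector of power series over $R$, with coefficients tending to zero, and
\begin{equation}\label{reduction}
h(u)\equiv F(Ju)^{(p)}-Ju\quad\text{modulo }\pi.
\end{equation}

Since $F$ is not nilpotent, it restricts to an automorphism of a nonzero subspace of $\FF_p^N$. On the $\ov\FF_p$-span of this subspace, $y\mapsto Fy^{(p)}$ is a bijective $p$-linear map, so it has a basis of fixed vectors by Lang's theorem. The right side of \eqref{reduction} therefore has a nonzero root over $\ov\FF_p$. Its Jacobian is the invertible matrix $-J$. By Hensel's lemma, there is $u\in R^{\oplus N}$ with
$$h(u)=0,\qquad u\not\equiv0\ \text{modulo }\pi,\qquad dh_u\in GL_N(R).$$

Set $b=\pi u$. Proposition \ref{equations}, applied to $C=R/\pi^m$ and $I=(\pi)$, extends $M_0^{\otimes p}$ from $\ov S\times\ov\FF_p$ to each reduction of $S_b$ modulo $\pi^m$. By uniqueness, these extensions form a compatible system. Grothendieck's existence theorem gives the line bundle $M_1$.

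It remains to prove rigidity. The map $\mu_{M_1}:R^{\oplus N}\to H^2(S_b,\cO)$ is a map of free $R$-modules of rank $N$, so it is enough to show that it is injective. Let $w$ be in its kernel. Then $M_1$ extends to the surface $S_{\pi(u+\eps w)}$ over $R[\eps]$. Apply Proposition \ref{equations} to $C=R[\eps]/\pi^m$ and $I=(\pi,\eps)$, for every $m$. We find
$$0=\gamma(\pi(u+\eps w))=\eps\,\pi^p\,dh_u(w)$$
in $R[\eps]^{\oplus N}$. Since $dh_u$ is invertible, $w=0$.
\end{proof}

\begin{remark}
The new pair is rigid although its reduction is not: the obstruction map of $M_0^{\otimes p}$ vanishes identically in characteristic $p$. This is what allows two different rigid pairs to have the same reduction.
\end{remark}

\begin{proof}[Proof of Theorem \ref{sheaves}]
By Corollary \ref{exists}, choose a rigid pair $(S_0,M_0)$ and a basis $f_0,\dots,f_N$ of $H^0(X,L)$ with $S_0=\{f_0=0\}$. Enlarge $K$ so that these data are defined over $K$, and so that $\Knum(X)$ is generated by vector bundles defined over $K$. Spread out $X$, $L$, the $f_j$ and $M_0$ over a finitely generated ring $A$ with fraction field $K$. After inverting an element of $A$, we may assume:
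\begin{itemize}
\item $A$ is smooth over $\Z$.
\item $X$ and $S_0$ are smooth and projective over $A$, with geometrically connected fibers.
\item Every fiber of $S_0$ has $h^1(\cO)=0$ and $h^2(\cO)=N$.
\item $\mu_{M_0}:A^{\oplus N}\to H^2(S_0,\cO)$ is an isomorphism.
\end{itemize}
By Proposition \ref{primes} in Appendix A, for infinitely many $p$ there is an embedding $A\hookrightarrow\Z_p$ for which $F$ is not nilpotent. Fix one. It gives inclusions $K\subset\Q_p\subset\Omega$, and Proposition \ref{lifting} produces a pair $(S_b,M_1)$.

By Lemma \ref{algebraic}, $b$ is algebraic over $K$. Some coordinate $b_j$ has $p$-adic valuation $1/(p-1)$, so
$$[K(b):K]\geq[\Q_p(b_j):\Q_p]\geq p-1.$$
The generic fiber of $(S_b,M_1)$ descends to a subfield of $\Omega$ which is finitely generated over $K$. Embed that subfield in $\C$, extending the given inclusion $K\subset\C$. We obtain a rigid pair on $X$, still denoted $(S_b,M_1)$, whose surface has $[K(b):K]$ conjugates. Since $H^1(S_b,\cO)=0$, the Picard scheme of $S_b$ is \'etale. Thus $M_1$ descends to $\ov K$, and hence to a finite extension of $K$.

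Let $E_0$ and $E_1$ be the direct images on $X$ of $M_0^{\otimes p}$ and $M_1$. Both are spherical by Lemma \ref{spherical}. It remains to compare their classes.

The corresponding sheaves $\mathcal E_0$ and $\mathcal E_1$ on $\cX_R$ are flat over $R$, with isomorphic special fibers. Let $V$ be a vector bundle on $X$ defined over $K$, and extend $V_\Omega$ to a coherent sheaf $\mathcal V$ on $\cX_R$. As $\cX_R$ is regular, $\mathcal V\otimes^{\mathbf L}\mathcal E_j$ is a perfect complex, so its Euler characteristics on the generic and special fibers agree. Euler characteristics are unchanged by field extension, and therefore
$$\chi(X,V\otimes E_0)=\chi(X,V\otimes E_1).$$
Such bundles $V$ generate $\Knum(X)$, so $E_0$ and $E_1$ are numerically equivalent. Finally, $H^2(\cO_X)=0$ and the Lefschetz theorems imply that $H^{\mathrm{even}}(X,\Q)$ is spanned by algebraic classes. By Riemann-Roch and Poincar\'e duality, $E_0$ and $E_1$ have the same Chern character.
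\end{proof}

\section{Galois Action}\label{galois}
\noindent
A stability condition is a pair $\sigma=(Z,\cP)$, where $Z$ is the central charge and $\cP$ is a slicing. For a nonzero object $E$, let $\phi^+_\cP(E)$ and $\phi^-_\cP(E)$ be the largest and smallest phases of its Harder-Narasimhan factors. The axioms of a slicing give
\begin{equation}\label{homvanishing}
\Hom(E,E')=0\quad\text{whenever}\quad\phi^-_\cP(E)>\phi^+_\cP(E').
\end{equation}
Slicings carry the generalized metric
$$d(\cP,\cQ)=\sup_{E\neq0}\,\max\big\{|\phi^+_\cP(E)-\phi^+_\cQ(E)|,\ |\phi^-_\cP(E)-\phi^-_\cQ(E)|\big\},$$
for which $\sigma\mapsto\cP$ is continuous. We use two facts, valid both for $\Stab(X)$ and for the space of locally finite numerical stability conditions.
\begin{itemize}
\item If $(Z,\cP)$ and $(Z,\cQ)$ are stability conditions with $d(\cP,\cQ)<1$, then $\cP=\cQ$ \cite[Lemma 6.4]{bridgeland}.
\item Each component is a Hausdorff manifold, mapped by the central charge locally homeomorphically to a finite-dimensional vector space \cite[Corollary 1.3]{bridgeland}, \cite{bayer}.
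\end{itemize}

Let $X_K$ be a model of $X$ over a finitely generated field $K\subset\C$, such that $\Knum(X)$ is generated by vector bundles defined over $K$. Set $\cG=\Aut(\C/K)$. Base change along $g\in\cG$ is an exact autoequivalence $E\mapsto gE$ of $D^b(X)$, which is only $K$-linear. It preserves the Euler pairing and fixes the objects defined over $K$, so it acts trivially on $\Knum(X)$. Hence $\cG$ acts on $\Stab(X)$ by
$$g(Z,\cP)=(Z,g\cP),$$
and this action preserves $d$. Let $\cG_\sigma$ be the stabilizer of $\sigma$.

Galois actions on stability conditions were studied by Sosna \cite{sosna}. The next lemma is the standard argument for numerically trivial symmetries; compare the appendix of \cite{huybrechts}.

\begin{lemma}\label{constant}
The subgroup $\cG_\sigma\subset\cG$ depends only on the connected component of $\sigma$.
\end{lemma}
\begin{proof}
Let $\sigma=(Z,\cP)$ and $\sigma'=(Z',\cP')$ satisfy $d(\cP,\cP')<1/2$. For $g\in\cG_\sigma$,
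$$d(g\cP',\cP')\leq d(g\cP',g\cP)+d(\cP,\cP')<1.$$
Since $g\sigma'$ and $\sigma'$ have the same central charge, they are equal. By symmetry $\cG_\sigma=\cG_{\sigma'}$, so the stabilizer is locally constant.
\end{proof}

\noindent
We do not assume that $\sigma$ is defined over a finitely generated field. The following substitute is enough.

\begin{lemma}\label{dichotomy}
For every $\sigma$, at least one of the following holds:
\begin{itemize}
\item The orbit $\cG\sigma$ meets uncountably many components.
\item The closure of the image of $\cG_\sigma$ in $\Gal(\ov K/K)$ has finite index.
\end{itemize}
\end{lemma}
\begin{proof}
Each component is second countable, by the Poincar\'e-Volterra theorem. Its points with a given central charge form a discrete set, which is therefore countable. If the first alternative fails, it follows that $\cG\sigma$ is countable, so $\cG_\sigma$ has countable index. The restriction $\cG\to\Gal(\ov K/K)$ is surjective, so the closed subgroup in the second alternative also has countable index. It then has positive Haar measure, and hence finite index.
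\end{proof}

\section{Spherical Twists}
\noindent
For a spherical object $E$, Seidel-Thomas \cite{st} constructed an autoequivalence $T_E$ of $D^b(X)$, whose Fourier-Mukai kernel is the cone of $E^\vee\boxtimes E\to\cO_\Delta$. It fits into exact triangles
$$R\Hom(E,V)\otimes E\to V\to T_E(V).$$
The following properties are immediate from this description.
\begin{enumerate}
\item $T_E(E)\simeq E[-2]$.
\item The morphism $V\to T_E(V)$ is an isomorphism away from $\supp E$.
\item For $g\in\cG$, we have $g\,T_E(V)\simeq T_{gE}(gV)$.
\item The action of $T_E$ on cohomology, and thus on $\Knum(X)$, depends only on the Chern character of $E$.
\end{enumerate}
A single twist need not act on $\Lambda$, but it always acts on slicings.

\begin{lemma}\label{separate}
Let $\cP$ be a slicing, let $E$ be spherical, and let $k$ be an integer with
$$2k>\phi^+_\cP(E)-\phi^-_\cP(E).$$
If $E'$ is spherical and $\supp E\not\subset\supp E'$, then $T_E^k\cP\neq T_{E'}^k\cP$.
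\end{lemma}
\begin{proof}
Note that $k\geq1$. Suppose that both slicings equal $\cQ$. By (1),
$$\phi^-_\cQ(E)=\phi^-_\cP(T_E^{-k}E)=\phi^-_\cP(E)+2k>\phi^+_\cP(E)=\phi^+_\cQ(T_{E'}^kE).$$
So $\Hom(E,T_{E'}^kE)=0$ by \eqref{homvanishing}. On the other hand, composing $k$ of the morphisms in (2) gives a morphism $E\to T_{E'}^kE$ which is an isomorphism on $X\setminus\supp E'$. Since $E$ is nonzero on this open set, the morphism is nonzero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $K$ as in Section \ref{galois}, and enlarge it so that Theorem \ref{sheaves} holds. Write $\sigma=(Z,\cP)$ and $\Gamma=\cG_\sigma$. Every point of $\cG\sigma$ has central charge $Z$. By Lemma \ref{dichotomy}, we may therefore assume that the closure of the image of $\Gamma$ in $\Gal(\ov K/K)$ has finite index $e$. For any stability condition $\tau$, set
$$n(\tau)=[\Gamma:\Gamma\cap\cG_\tau].$$
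By Lemma \ref{constant}, $n(\tau)$ depends only on the component of $\tau$. We will show that it takes arbitrarily large finite values on stability conditions with central charge $Z$.

Let $p$, $E_0$ and $E_1$ be as in Theorem \ref{sheaves}. Choose $k$ with $2k>\phi^+_\cP(E_1)-\phi^-_\cP(E_1)$, and set
$$\Psi_p=T_{E_0}^{-k}\circ T_{E_1}^k.$$
By (4), $\Psi_p$ acts trivially on $\Knum(X)$. Hence $\sigma_p=(Z,\Psi_p\cP)$ is a point of $\Stab(X)$. An element $g\in\Gamma$ fixes $\cP$ and $E_0$, so (3) gives
$$g\Psi_p\cP=T_{E_0}^{-k}\,T_{gE_1}^k\cP.$$
Thus $g$ fixes $\sigma_p$ if and only if
\begin{equation}\label{criterion}
T_{gE_1}^k\cP=T_{E_1}^k\cP.
\end{equation}

Since $E_1$ is defined over a finite extension of $K$, condition \eqref{criterion} holds on a subgroup of finite index in $\Gamma$. So $n(\sigma_p)$ is finite. Conversely, by Lemma \ref{separate}, condition \eqref{criterion} forces $g$ to preserve the irreducible surface $\supp E_1$. This surface has at least $p-1$ conjugates under $\Gal(\ov K/K)$, hence at least $(p-1)/e$ under $\Gamma$. We conclude that
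$$\frac{p-1}{e}\leq n(\sigma_p)<\infty.$$
As $p$ ranges over an infinite set of primes, the $\sigma_p$ meet infinitely many components.
\end{proof}

\begin{remark}
If $\sigma$ has only countably many Galois conjugates, the proof shows that the stabilizer of its component has infinite index in the group of autoequivalences acting trivially on $H^*(X,\Q)$. We make no claim about the number of components modulo autoequivalences.
\end{remark}

\begin{cor}
Let $X$ be a Calabi-Yau threefold, and let $Y$ be any smooth connected projective variety. Then the conclusion of Theorem \ref{main} holds for $X\times Y$.
\end{cor}
\begin{proof}
Section \ref{galois} applies to any smooth projective variety. Choose $K$ so that $X$, $Y$ and generators of $\Knum(X\times Y)$ are defined over it, and then enlarge it as in Theorem \ref{sheaves}. Replace $T_E$ by the external product $T_E\boxtimes\mathrm{id}_Y$, which is again an equivalence \cite[Section 2.1]{orlov}. It sends $E\boxtimes\cO_Y$ to its shift by $-2$, satisfies (2) with $\supp E\times Y$ in place of $\supp E$, and satisfies (3) and (4). The proof of Lemma \ref{separate} applies with $E\boxtimes\cO_Y$ as the test object, and the proof of Theorem \ref{main} is otherwise unchanged.
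\end{proof}

\section{Appendix A}
\noindent
We supply the primes used in the proof of Theorem \ref{sheaves}. The argument over a number field is the one used for abelian surfaces by Ogus \cite{ogus} and for K3 surfaces by Bogomolov-Zarhin \cite{bz}. For larger $p_g$ it does not give ordinary reduction, but it does give a nonzero trace, which is all we need.

\begin{prop}\label{primes}
Let $A$ be an integral domain which is smooth over $\Z$. Let $S$ be a smooth projective surface over $A$ whose fibers are geometrically connected, with $h^1(\cO)=0$ and $h^2(\cO)>0$. Then for infinitely many primes $p$, there is an injective homomorphism $A\to\Z_p$ such that Frobenius has nonzero trace on $H^2(S_{\FF_p},\cO)$. In particular, it is not nilpotent.
\end{prop}
\begin{proof}
A closed point of $\Spec(A\otimes\Q)$ gives a homomorphism $A\to\cO_k[1/m]$, where $k$ is a number field. The surface $S_k$ has first and third Betti numbers zero. Let $r$ be its second Betti number, choose a prime $\ell>2r$, and set
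$$V=H^2_{\text{\'et}}(S_{\ov k},\Q_\ell(1)).$$
After enlarging $k$, we may assume that $\Gal(\ov k/k)$ acts trivially on the reduction modulo $\ell$ of a stable lattice in $V$.

Let $\mathfrak p$ be a prime of $k$ with residue field $\FF_p$, where $p\nmid m\ell$. By the Lefschetz trace formula and Deligne's theorem \cite{deligne},
$$\#S(\FF_p)=1+a_{\mathfrak p}+p^2,\qquad|a_{\mathfrak p}|\leq rp,$$
where $a_{\mathfrak p}/p$ is the trace of geometric Frobenius on $V$. Our choice of $k$ gives $a_{\mathfrak p}/p\equiv r$ modulo $\ell$. The coherent trace formula \cite{fulton} states that
$$\#S(\FF_p)\equiv\sum_q(-1)^q\operatorname{tr}\big(\mathrm{Frob}\mid H^q(S_{\FF_p},\cO)\big)\quad\text{modulo }p.$$
So the trace of Frobenius on $H^2(S_{\FF_p},\cO)$ is $a_{\mathfrak p}$ modulo $p$. If it vanishes, then $a_{\mathfrak p}/p$ is an integer in $[-r,r]$ congruent to $r$ modulo $\ell$, and hence equals $r$.

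Suppose that this happens for all but finitely many such $\mathfrak p$. The primes of degree one have density one, so by Chebotarev's theorem the character of $V$ is identically $r$. The semisimplification of $V$ is then trivial. But by the Hodge-Tate decomposition \cite{faltings}, $V$ is Hodge-Tate at the places above $\ell$, with the weights $1$ and $-1$ each occurring $h^2(\cO)>0$ times. This is a contradiction. We obtain homomorphisms $A\to\FF_p$ with nonzero trace for infinitely many $p$.

It remains to lift such a homomorphism to an embedding. Near the given $\FF_p$-point, $\Spec A$ is \'etale over $\Spec\Z[z_1,\dots,z_d]$. Lift the values of the $z_j$ to elements of $\Z_p$ which are algebraically independent over $\Q$; this is possible because each residue class is uncountable. By Hensel's lemma, these values extend to a lift $A\to\Z_p$. Its kernel meets $\Z[z_1,\dots,z_d]$ trivially. Since $A$ is a domain whose fraction field is algebraic over $\Q(z_1,\dots,z_d)$, the kernel is zero.
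\end{proof}

\end{document}
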